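\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,booktabs,tikz-cd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\makeatletter
\let\c@equation\c@subsection
\makeatother
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{ex}[subsection]{Example}
\newtheorem{constr}[subsection]{Construction}

\newcommand{\Oo}{\mathcal O}
\newcommand{\sH}{\mathcal H}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\sL}{\mathcal L}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sHom}{\mathcal H\mathit{om}}
\newcommand{\sExt}{\mathcal E\mathit{xt}}
\DeclareMathOperator{\CH}{CH}
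\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\coker}{coker}

\title{Representing algebraic cycles by Gorenstein subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, on a smooth projective variety over an algebraically closed field, twice any algebraic cycle of codimension $c\geq 3$ is rationally equivalent to a combination of normal Gorenstein subvarieties. For every such $c$, the factor $2$ is optimal. The main step turns a Cohen--Macaulay sheaf with a symmetric form into a difference of two embedded Gorenstein subschemes. As applications, we compute the subgroup generated by Gorenstein subvarieties on large complex Grassmannians, and we prove that on complex Jacobians this subgroup contains the minimal classes of odd codimension.
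\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $c+d$. Borel and Haefliger asked whether every cycle of codimension $c$ on $X$ is equivalent to a combination of smooth subvarieties \cite[5.17]{BH}. In characteristic zero, Koll\'ar and Voisin proved this for rational equivalence when $d<c$ \cite{KV}, extending a theorem of Hironaka \cite{Hir}; their result was recently lifted to algebraic cobordism by Huang \cite{Hua}. For $d\geq c$ there are counterexamples \cite{HRT,BD,Ben}. The general result in that range is due to Kleiman \cite{Kle69}: after multiplication by $(c-1)!$, every cycle is a combination of generic degeneracy loci. These loci are smooth if $d\leq c+1$. For larger $d$ they are Cohen--Macaulay, but usually not Gorenstein.

This leaves the problem of deciding which singularities, and which denominators, are needed to generate the Chow groups in all dimensions. It is surveyed by Maggesi and Vezzosi \cite{MV}, who raise it for local complete intersections with rational coefficients. For smooth subvarieties, a positive answer with rational coefficients would contradict Hartshorne's conjecture \cite{BV}.

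In this article we solve the problem for Gorenstein singularities in codimension at least $3$. Call a Gorenstein subscheme of $X$ \emph{subcanonical} if its dualizing sheaf is the restriction of a line bundle on $X$, and consider the subgroups
\[
G^c(X)\subset \widetilde G^c(X)\subset \CH^c(X),
\]
where $G^c(X)$ is generated by the normal subcanonical Gorenstein subvarieties and $\widetilde G^c(X)$ by all Gorenstein subschemes. We prove that
\[
2\CH^c(X)\subset G^c(X)\qquad\text{for all $X$ and all $c\geq 3$}
\]
(Theorem~\ref{thm:twice}). Conversely, for each $c\geq 2$ we construct a cycle of codimension $c$ such that none of its odd multiples lies in $\widetilde G^c(X)$, even up to numerical equivalence (Theorem~\ref{thm:odd}). Thus, for $c\geq 3$, the least universal denominator is exactly $2$. For $c\geq 4$ and $d\geq c+2$, we are not aware of an earlier result providing any denominator.

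The positive statement comes from a description of subcanonical Gorenstein cycles in terms of bilinear algebra: they generate the same subgroup of $\CH^c(X)$ as Cohen--Macaulay sheaves with a non-degenerate symmetric form (Theorem~\ref{thm:sym}). To prove this, we write such a sheaf as a quotient of the twisted canonical sheaf of a determinantal scheme $W$ of codimension $c-1$. The form then becomes the polar part of a rational anticanonical section on $W$, and the zero scheme of this section is Gorenstein. The factor $2$ is the rank of the hyperbolic plane.

The construction and the obstruction match exactly on large Grassmannians in characteristic zero. There, a class of codimension $c\geq 3$ is a combination of Gorenstein subvarieties if and only if its Steenrod square $\Sq^2$ is divisible by the hyperplane class (Theorem~\ref{thm:grass}). On complex Jacobians, the minimal class $\theta^c/c!$ is such a combination for all odd $c\geq 3$ (Corollary~\ref{cor:jac}). This includes cases, such as $c=5$, where it is known not to be a combination of smooth subvarieties \cite{BD}.

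\begin{rem}
Theorems~\ref{thm:sym}, \ref{thm:twice} and~\ref{thm:odd} hold in every characteristic, including $2$. In codimension $2$, Gorenstein subschemes are local complete intersections. Our obstruction applies to them but our construction does not, and we make no claim about even multiples of cycles in that codimension.
\end{rem}

\subsection{Related constructions}
It is classical that regular anticanonical sections on Cohen--Macaulay schemes have Gorenstein zero schemes \cite[Proposition~3.3.18]{BrH}, and this is a basic tool of liaison theory \cite{KMMNP}. Forms on Cohen--Macaulay modules were studied by Pardon \cite{Par}, and Construction~\ref{constr:surgery} is an instance of algebraic surgery in the sense of Ranicki \cite{Ran}. Lemma~\ref{lem:R1} follows Hironaka's method \cite{Hir}, and the use of Steenrod squares to obstruct smoothing goes back to \cite{HRT}.

Theorem~\ref{thm:sym} has several predecessors. Smoke showed that Grothendieck groups of perfect modules over Cohen--Macaulay local rings are generated by cyclic modules \cite{Smo}. Eisenbud, Popescu and Walter described subcanonical subschemes of codimension $3$ as Lagrangian degeneracy loci \cite{EPW}. Hoyois, Jelisiejew, Nardin and Yakerson wrote a symmetric vector bundle, up to $\mathbf A^1$-homotopy, as a difference of two finite Gorenstein algebras with trivialized dualizing module \cite{HJNY}; those algebras are not required to embed in a given ambient space.

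\subsection*{Conventions}
We work over an algebraically closed field $k$. Varieties are integral. Throughout, $X$ is a smooth projective variety of dimension $n$ with a very ample line bundle $\Oo(1)$, and $h=c_1(\Oo(1))$. Codimensions are taken in $X$ unless stated otherwise. A subscheme of codimension $c$ is a closed subscheme, possibly empty, all of whose components have codimension $c$. For such a subscheme $Z$ we put $\omega_{Z/X}=\sExt^c(\Oo_Z,\Oo_X)$, and we say that $Z$ satisfies $(R_j)$ if its singular locus has codimension $>c+j$. A coherent sheaf $M$ supported in codimension $\geq c$ has a class $[M]\in\CH^c(X)$, given by its lengths at the points of codimension $c$. Its fiber at a closed point $x$ is denoted by $M(x)$.

\section{Symmetric Cohen--Macaulay sheaves}

In this section we set up the duality for Cohen--Macaulay sheaves and record some elementary facts about it.

Fix a line bundle $L$ on $X$. Its Cousin complex
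\[
0\to L\to \sH^0\xrightarrow{\partial}\sH^1\xrightarrow{\partial}\dotsb,\qquad
\sH^j=\bigoplus_{\operatorname{codim}x=j}i_{x*}H^j_x(L),
\]
is an injective resolution \cite[Chapters IV--VI]{Har}. Let $\sZ^j\subset\sH^j$ be the kernel of $\partial$. A map from a coherent sheaf to $\sH^j$ is determined by its stalks at the points of codimension $j$. Hence, if $F$ is coherent and supported in codimension $\geq j$, we have
\[
D_jF:=\sHom(F,\sZ^j)=\sExt^j(F,L).
\]

A coherent sheaf $F$ is \emph{Cohen--Macaulay of codimension $j$} if $\sExt^i(F,\Oo_X)=0$ for all $i\neq j$. Such a sheaf has the following standard properties \cite[\S\S2.1, 2.2 and Theorem~3.3.10]{BrH}.
\begin{itemize}
\item It has no nonzero subsheaf supported in codimension $>j$.
\item The sheaf $D_jF$ is Cohen--Macaulay of codimension $j$, with the same annihilator and the same generic lengths as $F$. The evaluation map $F\to D_jD_jF$ is an isomorphism.
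\item If $F$ is an $\Oo_W$-module for a subscheme $W$ of codimension $j$, then $F$ is locally free on the smooth locus of $W$. On that locus, $D_jF=F^\vee\otimes\omega_{W/X}\otimes L$.
\end{itemize}

\begin{defn}
Let $M$ be Cohen--Macaulay of codimension $c$. We call $M$ \emph{self-dual} if $M\simeq D_cM$. A \emph{symmetric sheaf} of codimension $c$ with values in $L$ is a pair $(M,b)$, where $b\colon\Sym^2M\to\sZ^c$ is a map whose adjoint $M\to D_cM$ is an isomorphism.
\end{defn}

\begin{ex}\label{ex:hyp}
If $F$ is Cohen--Macaulay of codimension $c$, the hyperbolic form $b((m,f),(m',f'))=f(m')+f'(m)$ makes $F\oplus D_cF$ a symmetric sheaf. Its class is $2[F]$.
\end{ex}

\begin{ex}\label{ex:cyclic}
Suppose that $M$ is self-dual and that its stalks at the points of codimension $c$ are cyclic. Then every isomorphism $M\simeq D_cM$ makes $M$ a symmetric sheaf. Indeed, the symmetry of the pairing $M\otimes M\to\sH^c$ can be tested on these stalks, and any bilinear map on a cyclic module is symmetric.
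\end{ex}

\begin{ex}\label{ex:gor}
Let $Z$ be a subscheme of codimension $c$ and $P$ a line bundle on $X$. Then $D_c(\Oo_Z\otimes P)=\omega_{Z/X}\otimes L\otimes P^{-1}$. Hence $\Oo_Z\otimes P$ is Cohen--Macaulay and self-dual if and only if $Z$ is Gorenstein and $\omega_{Z/X}\simeq (P^2\otimes L^{-1})|_Z$. In this case it is symmetric by Example~\ref{ex:cyclic}.
\end{ex}

\begin{defn}
A Cohen--Macaulay sheaf of codimension $c$ is \emph{neat} if, outside a closed subset of codimension $\geq c+2$, it is a line bundle on a smooth subscheme.
\end{defn}

If $\Oo_Z\otimes P$ is neat, then $Z$ is normal by Serre's criterion, so it is a disjoint union of normal subvarieties.

\begin{lem}\label{lem:pencil}
Let $N$ and $N'$ be Cohen--Macaulay of codimension $c-1$, and let $f\colon N\to N'$ be an isomorphism at all points of codimension $c-1$. Then $f$ is injective, $\coker f$ is Cohen--Macaulay of codimension $c$, and
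\[
D_c(\coker f)\simeq\coker(D_{c-1}f).
\]
The class $[\coker f]\in\CH^c(X)$ is the same for all such maps $f$.
\end{lem}

\begin{proof}
The kernel and cokernel of $f$ are supported in codimension $\geq c$, so the kernel vanishes. The next two claims follow from the long exact sequence of $\sExt$ sheaves.

Given two such maps $f_0$ and $f_1$, let $C$ be the cokernel of
\[
t_0f_0+t_1f_1\colon N\boxtimes\Oo(-1)\to N'\boxtimes\Oo
\]
on $X\times\bP^1$. It is supported in codimension $\geq c$. Since $f_0$ and $f_1$ are injective, $t_1$ and $t_0$ are nonzerodivisors on $C$. By \cite[Lemma~A.2.7]{Ful}, the cycle of $C$ restricts on the two corresponding fibers to the cycles of $\coker f_0$ and $\coker f_1$. These cycles are therefore rationally equivalent.
\end{proof}

\begin{rem}\label{rem:general}
Our general position arguments use only the following two facts, which hold in any characteristic.
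\begin{enumerate}
\item If $F$ is coherent and $F(-1)$ is globally generated, then $H^0(F)\to F/\fm_x^2F$ is surjective for every closed point $x$.
\item Let $A$ be an affine space, $T$ a scheme of finite type, and $B\subset T\times A$ a constructible subset. If the fibers of $B$ over the closed points of $T$ have codimension $\geq j$ in $A$, then the fiber of $B$ over a general point of $A$ has dimension $\leq\dim T-j$.
\end{enumerate}
They imply the usual Bertini theorems on any smooth open set where $F$ is locally free: a general section has smooth zero scheme there, and a general matrix is transverse to the rank strata.
\end{rem}

\section{From symmetric sheaves to Gorenstein subschemes}

This section is devoted to the following theorem.

\begin{thm}\label{thm:sym}
Let $(M,b)$ be a symmetric sheaf of codimension $c\geq 3$ with values in $L$.
\begin{enumerate}
\item There are Gorenstein subschemes $Z,Z'\subset X$ of codimension $c$ and an integer $m$ such that
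\[
[M]=[Z]-[Z'],\qquad \omega_{Z/X}\simeq L(2m)|_Z,\qquad \omega_{Z'/X}\simeq L(2m)|_{Z'}.
\]
\item Suppose that $M$ is an $\Oo_W$-module, where $W$ is a Cohen--Macaulay subscheme of codimension $c-1$ satisfying $(R_2)$. Then $[M]\in G^c(X)$.
\end{enumerate}
\end{thm}

By (1) and Example~\ref{ex:gor}, the symmetric sheaves with values in all line bundles generate the same subgroup of $\CH^c(X)$ as the subcanonical Gorenstein subschemes.

We shall cover $M$ by a sheaf $Q$ of codimension $c-1$ and trade $M$ for two self-dual quotients of $D_{c-1}Q$. This is done for two choices of $Q$. A sum of line bundles on $W$ produces neat sheaves, and a twisted canonical sheaf produces twisted structure sheaves. The properties of $Q$ that we need are as follows.

\begin{defn}
A \emph{carrier} for $(M,b)$ consists of a reduced subscheme $W$ of codimension $c-1$, an $\Oo_W$-module $Q$ that is Cohen--Macaulay of codimension $c-1$, and a surjection $p\colon Q\to M$, such that:
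\begin{enumerate}
\item[(C1)] there is a map $\beta\colon\Sym^2Q\to\sH^{c-1}$ with $\partial\beta=b\circ\Sym^2p$;
\item[(C2)] the sheaf $E(-1)$ is globally generated, where $E=D_{c-1}(\Sym^2Q)$.
\end{enumerate}
\end{defn}

We call a map $\beta$ as in (C1) a \emph{lift} of $b$. Since $\sH^\bullet$ is an injective resolution of $L$, a lift exists as soon as the global group $\Ext^c_X(\Sym^2Q,L)$ vanishes. The lifts form an affine space under $H^0(E)$. On the smooth locus of $W$, the sheaf $E$ is the vector bundle of symmetric bilinear forms on $Q$ with values in $\omega_{W/X}\otimes L$.

The notation used in the proof is listed below. From now on $D$ stands for $D_{c-1}$.

\begin{center}
\begin{tabular}{ll}
symbol & meaning\\
\toprule
$p\colon Q\to M$ & a carrier, supported on $W$\\
$\iota\colon N\to Q$ & the kernel of $p$\\
$E$ & the sheaf of regular symmetric forms on $Q$\\
$\beta$ & a rational symmetric form on $Q$ with polar part $b$\\
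$u_\beta\colon N\to DQ$ & the map induced by $\beta$\\
$M_\beta$ & the cokernel of $u_\beta$
\end{tabular}
\end{center}

\begin{constr}\label{constr:surgery}
Let $(W,Q,p)$ be a carrier and $\beta$ a lift of $b$. The kernel $N$ of $p$ is Cohen--Macaulay of codimension $c-1$, by the long exact sequence of $\sExt$ sheaves. Since $\sH^{c-1}$ is injective and $\sHom(M,\sH^{c-1})=0$, every local map $N\to\sH^{c-1}$ extends uniquely to $Q$. Therefore
\[
DN=\{f\in\sHom(Q,\sH^{c-1})\mid \partial f|_N=0\},
\]
and $f\mapsto\partial f$ defines a map $DN\to D_cM$ with kernel $DQ$.

The pairing $\partial\beta$ vanishes on $N\otimes Q$. Hence $q\mapsto\beta(q,-)$ defines maps $u_\beta\colon N\to DQ$ and $v_\beta\colon Q\to DN$, which fit in a commutative diagram
\begin{equation}\label{eq:diagram}
\begin{tikzcd}
0\ar[r] & N\ar[r,"\iota"]\ar[d,"u_\beta"] & Q\ar[r,"p"]\ar[d,"v_\beta"] & M\ar[r]\ar[d,"b","\simeq"'] & 0\\
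0\ar[r] & DQ\ar[r] & DN\ar[r] & D_cM\ar[r] & 0.
\end{tikzcd}
\end{equation}
Both rows are exact; the map $DN\to D_cM$ is onto because $b\circ p$ is. Since $\beta$ is symmetric, the evaluation isomorphism $Q\simeq DDQ$ identifies $v_\beta$ with $Du_\beta$. We put $M_\beta=\coker u_\beta$.

The triple $(W,Q,0)$ is also a carrier for the zero sheaf, whose lifts are the sections $\gamma\in H^0(E)$. The same construction then gives $u_\gamma\colon Q\to DQ$ and $M_\gamma=\coker u_\gamma$.
\end{constr}

\begin{prop}\label{prop:surgery}
Let $(W,Q,p)$ be a carrier for $(M,b)$, let $\beta$ be a general lift of $b$, and let $\gamma\in H^0(E)$ be general.
\begin{enumerate}
\item The sheaves $M_\beta$ and $M_\gamma$ are Cohen--Macaulay of codimension $c$ and self-dual, and
\[
[M]=[M_\beta]-[M_\gamma].
\]
\item If $W$ satisfies $(R_2)$, then $M_\beta$ and $M_\gamma$ are neat.
\end{enumerate}
\end{prop}

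\begin{proof}
The assertions about $M_\gamma$ alone are the case $M=0$ of those about $M_\beta$.

(1) On each component of $W$, choose a closed point where $W$ is smooth and $M$ vanishes. The value of $u_\beta$ at this point is a symmetric matrix, and by (C2) every symmetric matrix occurs. For general $\beta$, the map $u_\beta$ is thus an isomorphism at the generic points of $W$. By Lemma~\ref{lem:pencil}, $M_\beta$ is Cohen--Macaulay of codimension $c$ and $D_cM_\beta\simeq\coker v_\beta$. The snake lemma applied to \eqref{eq:diagram} gives $M_\beta\simeq\coker v_\beta$, so $M_\beta$ is self-dual.

The cokernel of $u_\gamma\circ\iota\colon N\to DQ$ is an extension of $M_\gamma$ by $M$. By Lemma~\ref{lem:pencil}, it has the same class as the cokernel of $u_\beta$. This proves the formula.

(2) The singular locus of $W$ has codimension $\geq c+2$, so we may work near a smooth closed point $x\in W$. There $N$ and $Q$ are vector bundles on $W$ of the same rank $t$, and we identify $DQ$ with $Q^\vee$. Fix a lift $\beta_0$ and write $\beta=\beta_0+s$ with $s\in H^0(E)$, so that
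\[
u_\beta=u_{\beta_0}+s\circ\iota.
\]
By (C2) and Remark~\ref{rem:general}, the $1$-jet of $s$ at $x$ is arbitrary. Diagram \eqref{eq:diagram} yields an exact sequence of vector bundles
\[
0\to N\xrightarrow{(\iota,u_\beta)}Q\oplus DQ\to DN\to 0
\]
near $x$. Hence $\iota(x)$ is injective on the kernel of $u_\beta(x)$.

Let $\Pi\subset N(x)$ be a subspace of dimension $j$ on which $\iota(x)$ is injective. Requiring $u_\beta(x)$ to kill $\Pi$ prescribes the symmetric form $s(x)$ on $\iota(\Pi)\times Q(x)$. This condition is either impossible or of codimension $jt-\binom j2$. Since $\Pi$ varies in dimension $j(t-j)$, the lifts $\beta$ for which $u_\beta(x)$ has corank $\geq j$ form a subset of codimension at least
\[
jt-\tbinom j2-j(t-j)=\tbinom{j+1}2.
\]
For general $\beta$, the locus where $u_\beta$ has corank $\geq2$ therefore has codimension $\geq 3$ in $W$, that is, codimension $\geq c+2$ in $X$.

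Suppose now that $u_\beta(x)$ has corank $1$. Then $M_\beta\simeq\Oo_W/(\det u_\beta)$ near $x$. Let $\nu$ span the kernel of $u_\beta(x)$ and put $q=\iota(\nu)\neq0$. For all $\nu'\in N(x)$, symmetry gives
\[
\langle u_\beta\nu',q\rangle=\langle u_\beta\nu,\iota\nu'\rangle=0,
\]
so the image of $u_\beta(x)$ is the annihilator of $q$. The adjugate matrix of $u_\beta(x)$ is thus a nonzero multiple of $\nu\otimes q$. If we add to $s$ a section $s'$ vanishing at $x$, the differential of $\det u_\beta$ at $x$ changes by a fixed nonzero multiple of $(ds')(q,q)$, which is an arbitrary cotangent vector of $W$.

It follows that the lifts for which $u_\beta(x)$ has corank $1$ and $d(\det u_\beta)$ vanishes at $x$ form a subset of codimension $\geq1+\dim W$. For general $\beta$, the zero scheme of $\det u_\beta$ is therefore smooth at all points of corank $1$, and $M_\beta$ is neat.
\end{proof}

We now construct the two carriers.

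\begin{lem}\label{lem:free}
Suppose that $M$ is an $\Oo_W$-module, where $W$ is reduced and Cohen--Macaulay of codimension $c-1$. For $a\gg0$ there is a surjection $p\colon\Oo_W(-a)^t\to M$, and every such surjection defines a carrier.
\end{lem}

\begin{proof}
Here $\Sym^2Q$ is a sum of copies of $\Oo_W(-2a)$. Hence $E$ is a sum of copies of $\omega_{W/X}\otimes L(2a)$, and $\Ext^c_X(\Sym^2Q,L)=H^1(E)$. All claims follow from Serre's theorems.
\end{proof}

\begin{prop}\label{prop:det}
Let $c\geq 3$. Every symmetric sheaf $(M,b)$ of codimension $c$ has a carrier $(W,Q,p)$ such that $DQ\simeq\Oo_W\otimes L(m)$ for some $m$. If $M$ is neat, we can also arrange that $W$ satisfies $(R_2)$.
\end{prop}

\begin{proof}
Let $I$ be the annihilator of $M$ and $Y$ the subscheme it defines. Choose $e\geq1$ such that $I(e-1)$ is globally generated. Let $V$ be the zero scheme of general sections $f_1,\dotsc,f_{c-3}$ of $I(e)$, so that $V=X$ if $c=3$. Then $V\smallsetminus Y$ is smooth of codimension $c-3$, and $Y$ has codimension $c$. Hence $V$ is a complete intersection. Put
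\[
L_V=\omega_{V/X}\otimes L=L((c-3)e)|_V.
\]

Choose $a$ so large that $M(a)$ is globally generated and that, for all $j\geq2a$, the sheaf $L_V(j-1)$ is globally generated and $L_V(j)$ has no higher cohomology. Choose a surjection $F=\Oo_X(-a)^t\to M$ with $t\geq 1$, and let $K$ be its kernel. Choose $a'\geq a$ such that $K(a'-1)$ is globally generated. Finally, put $F'=\Oo_X(-a')^{t+1}$ and let
\[
\varphi\colon F'\to K\subset F
\]
be a general map. We define $Q=\coker(\varphi|_V)$, and we let $W\subset V$ be the subscheme cut out by the maximal minors of $\varphi$. Then $Q$ is an $\Oo_W$-module, and $F\to M$ factors through a surjection $p\colon Q\to M$.

\emph{The scheme $W$ and the dual of $Q$.}
Outside $Y$ we have $K=F$, so $\varphi$ is transverse to the rank strata on $V\smallsetminus Y$. Thus $W\smallsetminus Y$ has codimension $2$ in $V$, and it is smooth outside a subset of codimension $\geq6$ in $V$. Since $Y$ has codimension $3$ in $V$, the ideal of $W$ in $\Oo_V$ has grade $2$. By \cite[Theorem~A2.10]{Eis}, the following complexes on $V$ are exact, where $\Oo(l)=\det F\otimes\det F'^{\vee}$:
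\begin{gather*}
0\to F^\vee\to F'^\vee\to\Oo_V(l)\to\Oo_W(l)\to0,\\
0\to\Oo_V(-l)\to F'\to F\to Q\to0,\\
0\to\textstyle\bigwedge^2F'\to F'\otimes F\to\Sym^2F\to\Sym^2Q\to0.
\end{gather*}
The first shows that $W$ is Cohen--Macaulay of codimension $c-1$. It is generically smooth, hence reduced. The second shows that $Q$ is Cohen--Macaulay of codimension $c-1$. These two resolutions are dual to each other, so
\[
DQ=\sExt^2_{\Oo_V}(Q,L_V)\simeq\Oo_W\otimes L(m),\qquad m=l+(c-3)e.
\]

\emph{Conditions} (C1) \emph{and} (C2).
The third complex resolves $\Sym^2Q$ by sums of sheaves $\Oo_V(-j)$ with $j\geq2a$, placed in homological degrees $i=0,1,2$. For these $i$ and $j$ we have
\[
\Ext_X^{c-i}(\Oo_V(-j),L)=H^{3-i}(V,L_V(j))=0.
\]
Hence $\Ext^c_X(\Sym^2Q,L)=0$, which gives (C1). The same resolution exhibits $E=\sExt^2_{\Oo_V}(\Sym^2Q,L_V)$ as a quotient of a sum of copies of $L_V(2a')$, which gives (C2).

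\emph{The neat case.}
It remains to bound the singular locus of $W$ along $Y$. Let $x$ be a closed point of $Y$ near which $Y$ is smooth and $M$ is a line bundle on $Y$. The fiber $I(x)$ is the conormal space of $Y$, of dimension $c$. By the general choice of $V$, we may assume that $df_1,\dotsc,df_{c-3}$ are independent at $x$, since this fails in codimension $\geq4$ in $Y$.

In a suitable local basis of $F$ we have $K=I\oplus\Oo_X^{t-1}$. The value at $x$ of $\varphi\colon F'\to K$ is therefore an arbitrary pair of linear maps
\[
\varphi_1\colon k^{t+1}\to I(x),\qquad\varphi_2\colon k^{t+1}\to k^{t-1}.
\]
The map $\varphi_2$ is surjective outside a set of codimension $\geq3$. When it is, column operations show that the maximal minors of $\varphi$ generate the same ideal near $x$ as two sections of $I$, whose differentials are the images under $\varphi_1$ of a basis of $\ker\varphi_2$. So $W$ is smooth at $x$ provided that
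\[
\ker\varphi_2\to I(x)/\langle df_1,\dotsc,df_{c-3}\rangle
\]
is injective. This is an arbitrary $3\times2$ matrix, which drops rank in codimension $2$. By Remark~\ref{rem:general}, for general $\varphi$ the singular points of $W$ on $Y$ form a subset of codimension $\geq c+2$ in $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
(1) Apply Proposition~\ref{prop:surgery} to the carrier of Proposition~\ref{prop:det}. The sheaves $M_\beta$ and $M_\gamma$ are quotients of $\Oo_W\otimes L(m)$, so they have the form $\Oo_Z\otimes L(m)$ and $\Oo_{Z'}\otimes L(m)$. They are Cohen--Macaulay and self-dual, and we conclude by Example~\ref{ex:gor}.

If $M$ is neat, the same two propositions allow us to take $M_\beta$ and $M_\gamma$ neat, so that $Z$ and $Z'$ are normal. Thus every neat symmetric sheaf has its class in $G^c(X)$.

(2) The scheme $W$ is Cohen--Macaulay and generically smooth, hence reduced. Applying Proposition~\ref{prop:surgery} to the carrier of Lemma~\ref{lem:free}, we write $[M]$ as the difference of the classes of two neat self-dual sheaves. These sheaves are symmetric by Example~\ref{ex:cyclic}, so their classes lie in $G^c(X)$ by the previous paragraph.
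\end{proof}

\section{Twice a cycle is a Gorenstein cycle}

We can now prove our main result.

\begin{thm}\label{thm:twice}
Let $X$ be a smooth projective variety and $c\geq3$. For every $\alpha\in\CH^c(X)$, the class $2\alpha$ is a $\Z$-linear combination of classes of normal subcanonical Gorenstein subvarieties of $X$.
\end{thm}

We shall apply Theorem~\ref{thm:sym}(2) to hyperbolic forms. The next two lemmas provide the required subscheme $W$.

\begin{lem}\label{lem:envelope}
Let $S\subset X$ be a subvariety of codimension $c\geq2$ satisfying $(R_1)$. Then $S$ lies in a complete intersection $W$ of codimension $c-1$ satisfying $(R_2)$.
\end{lem}

\begin{proof}
Let $W$ be cut out by $c-1$ general sections of $I_S(e)$, with $e\gg0$. Then $W\smallsetminus S$ is smooth of codimension $c-1$. At a smooth point of $S$, the differentials of these sections form an arbitrary $c\times(c-1)$ matrix, which drops rank in codimension $2$. Now use Remark~\ref{rem:general}.
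\end{proof}

\begin{lem}\label{lem:R1}
For $c\geq2$, the group $\CH^c(X)$ is generated by subvarieties satisfying $(R_1)$.
\end{lem}

\begin{proof}
Let $S\subset X$ be a subvariety of dimension $d=n-c$. Embed its normalization $S^\nu$ in $P=X\times\bP^N$ over $X$, and let $\pi\colon P\to X$ be the projection. The codimension of $S^\nu$ in $P$ is $r=c+N$. Polarize $P$ by $\Oo(1)\boxtimes\Oo(1)$, let $J$ be the ideal of $S^\nu$, and choose $e$ such that $J(e-1)$ is globally generated.

Let $T$ be the zero scheme of a general tuple $f\in H^0(J(e))^r$, and let $T'$ be the closure of $T\smallsetminus S^\nu$. Then $T\smallsetminus S^\nu$ is smooth of dimension $d$, and $T$ coincides with $S^\nu$ at the generic point of $S^\nu$. Hence
\[
[S]+\pi_*[T']=\pi_*[T]\in\Z h^c.
\]
The class $h^c$ is represented by a smooth linear section. It therefore suffices to find a closed subset of $X$ of dimension $\leq d-2$ over whose complement $T'$ is smooth and $\pi|_{T'}$ is a closed immersion. We bound the bad loci with Remark~\ref{rem:general}.

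(a) The subschemes of length $2$ of $P\smallsetminus S^\nu$ contained in a fiber of $\pi$ form a family of dimension at most $n+2N$. Each imposes $2r$ conditions on $f$. Those contained in $T$ thus form a family of dimension $\leq d-c$.

(b) Each point of $\pi^{-1}(S)\smallsetminus S^\nu$ imposes $r$ conditions on $f$. Those lying in $T$ thus form a set of dimension $\leq d+N-r=d-c$.

(c) The singular locus of $S^\nu$ has dimension $\leq d-2$. At a smooth point $x$ of $S^\nu$, the differential $df$ is an arbitrary linear map from the normal space to $k^r$, and $x\in T'$ only if this map is not invertible. Let $B\subset S^\nu$ be the preimage of the singular locus of $S$, so that $\dim B\leq d-1$. It follows that $\dim(T'\cap B)\leq d-2$. Likewise, the points where $df$ has corank $\geq2$ form a set of dimension $\leq d-4$.

(d) Let $x\in S^\nu\smallsetminus B$ be a point where $df$ has corank $1$. After a linear change of the $f_i$, the equations $f_1=\dots=f_{r-1}=0$ define a smooth germ of dimension $d+1$. In this germ $S^\nu$ is a smooth divisor $\{y=0\}$, and $f_r=yg$ with $g(x)=0$. By varying $f_r$ in $\fm_xJ/\fm_x^2J$, we can give $dg$ any value at $x$. Its vanishing is thus $d+1$ further conditions, so for general $f$ we have $dg\neq0$ at all such points. If $x\in T'$, it follows that $T'=\{g=0\}$ is smooth at $x$.

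The tangent space of $T'$ at such a point lies in the preimage of the line $\ker df$ of the normal space. Since $x\notin B$, the map $d\pi$ is injective on $T_xS^\nu$. Hence $\pi|_{T'}$ is unramified at $x$ unless this line lies in the image of $\ker d\pi$. That image has codimension $c$ in the normal space, so this happens on a set of dimension $\leq d-1-c$.

All the sets above have dimension $\leq d-2$. Away from the closure of their images in $X$, the scheme $T'$ is smooth and the proper map $\pi|_{T'}$ is injective and unramified. It is therefore a closed immersion there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twice}]
By Lemma~\ref{lem:R1}, we may assume that $\alpha=[S]$, where $S$ satisfies $(R_1)$. Choose $W\supset S$ as in Lemma~\ref{lem:envelope}. Let $Y\subset W$ be cut out by a section of $I_S(e)$, with $e\gg0$, that vanishes on no component of $W$. Then $Y$ is Cohen--Macaulay and $[Y]\in\Z h^c$. Choose an exact sequence of $\Oo_Y$-modules
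\[
0\to F\to P_{j-1}\to\dots\to P_0\to\Oo_S\to0,
\]
where each $P_i$ is a sum of twists of $\Oo_Y$ and $j>\dim Y$ is even. By the depth lemma, $F$ is Cohen--Macaulay of codimension $c$. Comparing lengths at the generic points of $Y$, we get $[F]-[S]\in\Z[Y]$.

The symmetric sheaf $F\oplus D_cF$ of Example~\ref{ex:hyp} is an $\Oo_W$-module, so $2[F]\in G^c(X)$ by Theorem~\ref{thm:sym}(2). Smooth linear sections are subcanonical, so $h^c\in G^c(X)$. Hence $2[S]\in G^c(X)$.
\end{proof}

The factor $2$ is unnecessary for subvarieties carrying a suitable theta characteristic.

\begin{cor}\label{cor:theta}
Let $S\subset X$ be a subvariety of codimension $c\geq3$ satisfying $(R_1)$. Suppose that some $\Oo_S$-module of generic rank $1$ is Cohen--Macaulay of codimension $c$ and self-dual with respect to a line bundle $L$ on $X$. Then $[S]\in G^c(X)$.
\end{cor}

\begin{proof}
This module is symmetric by Example~\ref{ex:cyclic}, and Theorem~\ref{thm:sym}(2) applies to it by Lemma~\ref{lem:envelope}.
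\end{proof}

\section{An obstruction modulo 2}

In this section we show that Theorem~\ref{thm:twice} is sharp, even if one allows Gorenstein subschemes that are neither reduced nor subcanonical.

\begin{thm}\label{thm:odd}
For every $c\geq2$, there are a smooth projective variety $X$ over $k$ and a class $\alpha\in\CH^c(X)$ such that no odd multiple of $\alpha$ is numerically equivalent to an element of $\widetilde G^c(X)$.
\end{thm}

The obstruction compares the Steenrod square of a Gorenstein subscheme with its self-intersection. Since our subschemes may be nonreduced and $k$ may have characteristic $2$, we use the well-known description of $\Sq^2$ by the Chern character.

\begin{constr}\label{constr:Sq}
Let $Y$ be a product of partial flag varieties, and put $\Ch^*(Y)=\CH^*(Y)/2$. The structure sheaves of the Schubert varieties form a basis of $K_0(Y)$, and their cycle classes form a basis of $\CH^*(Y)$. Hence, if $F^j\subset K_0(Y)$ is the subgroup where $\ch_i$ vanishes for all $i<j$, then $\ch_j$ induces an isomorphism $F^j/F^{j+1}\simeq\CH^j(Y)$.

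For $\xi\in F^j$, the element $\xi-(-1)^j\xi^\vee$ lies in $F^{j+1}$, and its Chern character in degree $j+1$ is $2\ch_{j+1}(\xi)$. This class is therefore integral. Modulo $2$ it depends only on $\ch_j(\xi)$, so we obtain an additive map
\[
\Sq^2\colon\Ch^j(Y)\to\Ch^{j+1}(Y),\qquad\ch_j(\xi)\mapsto2\ch_{j+1}(\xi).
\]
Since $\ch$ is a natural ring homomorphism, $\Sq^2$ is a derivation that commutes with pullbacks. Taking $\xi=[\sL]-1$ for a line bundle $\sL$ shows that $\Sq^2x=x^2$ for divisor classes $x$.
\end{constr}

Let $\Gr=\Gr(r,r+s)$ be the Grassmannian of $r$-planes in $k^{r+s}$, and let $e_i$ be the $i$th Chern class of the dual tautological subbundle. In degrees $\leq\min(r,s)$, the ring $\Ch^*(\Gr)$ agrees with the polynomial ring $R=\bF_2[e_1,e_2,\dotsc]$. The splitting principle gives
\begin{equation}\label{eq:wu}
\Sq^2e_i=e_1e_i+(i+1)e_{i+1}.
\end{equation}

\begin{prop}\label{prop:eigen}
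Assume $r,s\geq3c+1$, and let $Y$ be $\Gr$ or $\Gr\times\Gr$. If $Z\subset Y$ is a Gorenstein subscheme of codimension $c$, then
\[
\Sq^2[Z]=\ell\cdot[Z]\quad\text{in }\Ch^{c+1}(Y)
\]
for some $\ell\in\Ch^1(Y)$.
\end{prop}

\begin{proof}
Let $\iota\colon Z\to Y$ be the inclusion. The sheaf $\omega_{Z/Y}$ is invertible, so we can define
\[
\lambda=c_1(\omega_{Z/Y}),\qquad z_j=\iota_*(\lambda^j\cap[Z])\in\CH^{c+j}(Y).
\]
Since $Z$ is Cohen--Macaulay, $[\omega_{Z/Y}]=(-1)^c[\Oo_Z]^\vee$ in $K_0(Y)$. By Riemann--Roch for singular schemes \cite[Theorem~18.3]{Ful}, the Chern character of $[\omega_{Z/Y}]-[\Oo_Z]$ in degree $c+1$ is $z_1$. Hence $z_1=-2\ch_{c+1}(\Oo_Z)$, which reduces to $\Sq^2z_0$ modulo $2$.

Let $\Delta^!\colon\CH_*(Z\times Z)\to\CH_*(Z)$ be the refined Gysin map for the diagonal of $Y$. It commutes with proper pushforward and with Chern classes \cite[Theorem~6.2 and Proposition~6.3]{Ful}. The two pullbacks of $\omega_{Z/Y}$ to $Z\times Z$ agree on the diagonal, so
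\[
z_iz_j=\iota_*\bigl(\lambda^{i+j}\cap\Delta^!([Z]\times[Z])\bigr).
\]
In particular, $z_1z_{j-1}=z_0z_j$ for all $j\geq1$.

Now reduce modulo $2$. If $z_0=0$ there is nothing to prove, so assume $z_0\neq0$. For $j\leq c+1$ the above relations have degree $\leq3c+1$, so they hold in the polynomial ring $R$, respectively $R\otimes R$. In that ring they imply
\[
z_1^{c+1}=z_0^c\,z_{c+1}.
\]
Let $v$ be the valuation defined by an irreducible factor of $z_0$. Since $z_0$ has degree $c$, we have $v(z_0)\leq c$, and therefore
\[
v(z_1)\geq\frac c{c+1}\,v(z_0)>v(z_0)-1.
\]
Thus $z_0$ divides $z_1$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Let $Y=\Gr\times\Gr$ with $r,s\geq3c+1$, and write $e_i$ and $e_i'$ for the classes pulled back from the two factors. Let $\sigma$ be the involution exchanging the factors. Choose an elliptic curve $C$ with a point $\tau$ of order $2$, and let
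\[
q\colon Y\times C\to X
\]
be the quotient by the free involution $(y,t)\mapsto(\sigma y,t+\tau)$. Then $X$ is smooth and projective. We take $\alpha=q_*(e_c\times[C])$.

For $t\in C$, the map $j_t=q(-,t)$ identifies $Y$ with a fiber of $X\to C/\langle\tau\rangle$. Numerical and rational equivalence agree on $Y$. Hence $j^*=j_t^*\colon\CH^c(X)\to\CH^c(Y)$ is independent of $t$ and kills numerically trivial classes. Its image is $\sigma$-invariant, because $j_t\circ\sigma=j_{t+\tau}$.

Let $Z\subset X$ be Gorenstein of codimension $c$. For general $t$, the scheme $j_t^{-1}(Z)$ is a Cartier divisor on $Z$. It is therefore a Gorenstein subscheme of $Y$, with class $z=j^*[Z]$. By Proposition~\ref{prop:eigen}, we have $\Sq^2z=\ell z$ modulo $2$. If $z$ is nonzero modulo $2$, then $\ell$ is unique, hence $\sigma$-invariant, hence equal to $0$ or $e_1+e_1'$. Consequently, $\Sq^2j^*$ maps $\widetilde G^c(X)$ into the ideal $(e_1+e_1')$.

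On the other hand, $j^*\alpha=e_c+e_c'$. By \eqref{eq:wu},
\[
\Sq^2j^*\alpha\equiv e_1(e_c+e_c')+(c+1)(e_{c+1}+e_{c+1}')\pmod{e_1+e_1'}.
\]
This is nonzero since $c\geq2$, and it is unchanged if $\alpha$ is multiplied by an odd integer.
\end{proof}

\begin{cor}
Let $c\geq3$ and $m\in\Z$. The following are equivalent:
\begin{enumerate}
\item $m\CH^c(X)\subset G^c(X)$ for every smooth projective variety $X$ over $k$;
\item $m\CH^c(X)\subset\widetilde G^c(X)$ for every smooth projective variety $X$ over $k$;
\item $m$ is even.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (1) implies (2). Theorem~\ref{thm:odd} shows that (2) implies (3), and Theorem~\ref{thm:twice} that (3) implies (1).
\end{proof}

\section{Grassmannians and Jacobians}

The first counterexamples to the question of Borel and Haefliger were found on Grassmannians and on Jacobians. We end by examining Gorenstein cycles on these varieties.

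\begin{thm}\label{thm:grass}
Assume that $k$ has characteristic zero. Let $c\geq3$, and let $\Gr=\Gr(r,r+s)$ with $r,s\geq3c+1$. Then
\[
G^c(\Gr)=\widetilde G^c(\Gr)=\{\alpha\in\CH^c(\Gr)\mid\Sq^2\alpha\in e_1\Ch^c(\Gr)\}.
\]
In particular, the special Schubert class $e_c$ is a combination of Gorenstein subvarieties if and only if $c$ is odd.
\end{thm}

We keep these hypotheses in the next two lemmas, which supply the generators. We use the Pl\"ucker polarization, so that $h=e_1$.

\begin{lem}\label{lem:boundaries}
The image of $G^c(\Gr)$ in $\Ch^c(\Gr)$ contains $\Sq^2w$ and $e_1w$ for all $w\in\Ch^{c-1}(\Gr)$.
\end{lem}

\begin{proof}
We may assume that $w$ is the class of a Schubert variety $W$. It is normal and Cohen--Macaulay \cite{Hoc}. It also has a small resolution \cite{Zel}, whose fibers are finite outside a subset of codimension $\geq3$ in $W$. Hence $W$ satisfies $(R_2)$.

Let $L=\Oo(\epsilon)$ with $\epsilon\in\{0,1\}$. For $a\gg0$, the sheaf $Q=\omega_{W/\Gr}(-a)$ defines a carrier for the zero sheaf, and $DQ=\Oo_W(a+\epsilon)$. By Proposition~\ref{prop:surgery} and Example~\ref{ex:gor}, there is an exact sequence
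\[
0\to\omega_{W/\Gr}(-2a-\epsilon)\to\Oo_W\to\Oo_Z\to0
\]
with $Z$ normal, Gorenstein and subcanonical. Taking $\ch_c$, we find
\[
[Z]=2\ch_c(\Oo_W)+(2a+\epsilon)e_1[W]\equiv\Sq^2w+\epsilon e_1w\pmod 2.
\]
The two values of $\epsilon$ give the result.
\end{proof}

\begin{lem}\label{lem:squares}
Let $\rho_i=e_{2i}^2-e_{2i-1}e_{2i+1}$ for $i\geq1$. Every monomial of total degree $c$ in the classes $\rho_i$ lies in $G^c(\Gr)$.
\end{lem}

\begin{proof}
Let $4i\leq c$, and fix a subspace $A\subset k^{r+s}$ of dimension $s+2i-2$. By Giambelli's formula, $\rho_i$ is the class of the normal Schubert variety
\[
\Omega=\{\Lambda\in\Gr\mid\dim(\Lambda\cap A)\geq2i\}.
\]
Let $T\subset\Gr\times\Gr(2i,A)$ be the variety of pairs $(\Lambda,U)$ with $U\subset\Lambda$. It is smooth, and the projection $f\colon T\to\Gr$ is birational onto $\Omega$. Moreover, $T$ is the zero scheme of a regular section of $U^\vee\otimes(k^{r+s}/\Lambda)$. Writing $\sL=\det U^\vee$, adjunction gives
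\[
\omega_T\otimes f^*\omega_{\Gr}^{-1}\simeq\kappa^2,\qquad\kappa=\sL^{1-i}\otimes f^*\Oo(i).
\]

Up to a pullback from $\Gr$, the line bundle $\kappa\otimes\omega_T^{-1}$ is $\sL^{i-1}$. It is thus $f$-nef, and it is $f$-big because $f$ is birational onto its image. The relative Kawamata--Viehweg theorem \cite[Theorem~1-2-3]{KMM} gives $R^jf_*\kappa=0$ for $j>0$. By Grothendieck duality,
\[
R\sHom(f_*\kappa,\Oo_{\Gr})\simeq f_*\kappa[-4i].
\]
So $f_*\kappa$ is Cohen--Macaulay of codimension $4i$ and self-dual, and $\rho_i\in G^{4i}(\Gr)$ by Corollary~\ref{cor:theta}.

It remains to see that $G^*(\Gr)$ is closed under products. Let $Z_1$ and $Z_2$ be normal subcanonical Gorenstein subvarieties. The scheme
\[
\{(g,x_1,x_2)\in\mathrm{GL}_{r+s}\times Z_1\times Z_2\mid gx_1=x_2\}
\]
is smooth over $Z_1\times Z_2$, so it is normal and Gorenstein. In characteristic zero, its general fiber $gZ_1\cap Z_2$ over $\mathrm{GL}_{r+s}$ is again normal and Gorenstein. This intersection is proper and generically transverse \cite{Kle74}, so its class is $[Z_1][Z_2]$. Its relative dualizing sheaf is the tensor product of those of $gZ_1$ and $Z_2$, so it is subcanonical.
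\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grass}]
By Proposition~\ref{prop:eigen}, every $\alpha\in\widetilde G^c(\Gr)$ has $\Sq^2\alpha$ divisible by $e_1$. Conversely, suppose that $\Sq^2\alpha$ is divisible by $e_1$. By Theorem~\ref{thm:twice}, it is enough to prove that $\alpha\in G^c(\Gr)$ modulo $2$.

By \eqref{eq:wu}, the operation $\Sq^2$ induces on
\[
R/(e_1)=\bigotimes_{i\geq1}\bF_2[e_{2i},e_{2i+1}]
\]
the derivation $\delta$ with $\delta e_{2i}=e_{2i+1}$ and $\delta e_{2i+1}=0$. It satisfies $\delta^2=0$, and the cohomology of the $i$th factor is $\bF_2[e_{2i}^2]$. In $R/(e_1)$ we have
\[
\rho_1=e_2^2,\qquad\rho_i=e_{2i}^2+\delta(e_{2i-2}e_{2i+1})\quad(i\geq2).
\]
By the K\"unneth formula, the monomials in the $\rho_i$ therefore span the cohomology of $\delta$. The image of $\alpha$ is a cocycle, so modulo $2$ we can write $\alpha$ as $e_1w+\Sq^2w'$ plus a polynomial in the $\rho_i$. We conclude by Lemmas~\ref{lem:boundaries} and~\ref{lem:squares}. The assertion about $e_c$ follows from \eqref{eq:wu}.
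\end{proof}

\begin{cor}\label{cor:jac}
Let $J$ be the Jacobian of a smooth complex projective curve of genus $g$, and let $c$ be odd with $3\leq c<g$. Then $[W_{g-c}]\in G^c(J)$. In particular, its cohomology class $\theta^c/c!$ is a $\Z$-linear combination of classes of normal Gorenstein subvarieties.
\end{cor}

\begin{proof}
The subvariety $W_{g-c}$ is normal of codimension $c$. It is cut out by the maximal minors of a map of vector bundles $\varphi\colon F'\to F$ with $\operatorname{rk}F'-\operatorname{rk}F=c-1$ \cite[Chapter~IV, \S\S3--4]{ACGH}. For $1\leq i\leq c-2$, the Eagon--Northcott type complex $\mathcal C^i$ of $\varphi$ is a resolution of length $c$ of $\Sym^i(\coker\varphi)$, and its dual is $\mathcal C^{c-1-i}$ up to a line bundle \cite[Theorem~A2.10]{Eis}. For $i=(c-1)/2$, we obtain a self-dual Cohen--Macaulay sheaf of generic rank $1$ on $W_{g-c}$. Now apply Corollary~\ref{cor:theta}.
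\end{proof}

\begin{rem}
On a very general Jacobian of dimension $g\geq4c-2$, the class $\theta^c/c!$ is not a combination of smooth subvarieties for $c=5,9,17$, among other values \cite[Theorem~1.2]{BD}. The same holds for $2\theta^4/4!$ when $g\geq14$ \cite[Theorem~1.4]{BD}. Thus ``Gorenstein'' cannot be replaced by ``smooth'' in Corollary~\ref{cor:jac} or in Theorem~\ref{thm:twice}.
\end{rem}

We do not know whether the equality $G^c(X)=\widetilde G^c(X)$ of Theorem~\ref{thm:grass} holds for arbitrary $X$. For $c\geq3$, Theorem~\ref{thm:twice} shows that the quotient $\widetilde G^c(X)/G^c(X)$ is killed by $2$.

\end{document}
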